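\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\A{\mathbb A}
\renewcommand\P{\mathbb P}
\renewcommand\O{\mathcal O}
\newcommand\X{\mathcal X}
\newcommand\Y{\mathcal Y}
\renewcommand\L{\mathcal L}
\newcommand{\CM}{\operatorname{CM}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\WP}{\mathrm{WP}}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{ques}[defn]{Question}
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\numberwithin{equation}{section}

\title[Transcendence of minimal CM degrees]
{Transcendence of minimal CM degrees and Weil--Petersson areas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

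\begin{abstract}
In every dimension at least three we construct an algebraic family of cscK manifolds whose base contains curves with transcendental minimal CM degree. These degrees are also the Weil--Petersson areas of the curves, and they span an infinite dimensional vector space over $\Q$. It follows that no algebraic compactification of the moduli space, modular or not, carries the Weil--Petersson class, even with real coefficients.
\end{abstract}

\maketitle

\section{Introduction}

All varieties are complex. A \emph{polarized family} $(\X,\L)\to C$ is a flat projective morphism from a variety to a smooth curve, with a relatively ample $\Q$-line bundle. Let $(X,L)\to C^\circ$ be a smooth polarized family over a dense open subset of a smooth projective curve $C$. A \emph{filling of degree $d$} consists of a finite morphism $C'\to C$ of degree $d$ and a polarized family $(\X,\L)\to C'$ which extends the pull-back of $(X,L)$. The \emph{minimal CM degree} is
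\[
\CM_{\min}(X,L)=\inf \frac{\CM(\X,\L)}{d},
\]
where the infimum runs over all fillings of all degrees.

Odaka conjectured that K-semistable limits are characterized by minimizing the CM degree; see \cite{Od,Oh,Hat}. Ohno \cite{Oh} showed that a smooth fiber of a minimizer is slope semistable. For Fano families the characterization is known by \cite{BX,Fr2}. For other polarizations, Hattori \cite{Hat} and Frey \cite{Fr1} showed that a smooth limit with a constant scalar curvature K\"ahler (cscK) metric is a minimizer.

These results concern the separatedness of moduli. Compactness corresponds to the \emph{existence} of a minimizer. One exists for canonically polarized families \cite{WX} and for K-semistable Fano families \cite{LXZ}. In both cases there is a compact moduli space, and the Weil--Petersson form $\omega_{\WP}$ of the K\"ahler--Einstein metrics extends to it as a curvature current of the CM line bundle with bounded potentials \cite{SSW,LWX}. In particular algebraic curves have rational Weil--Petersson area. Rationality also holds for Calabi--Yau manifolds \cite{LS}.

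Fujiki and Schumacher \cite{FS} constructed the moduli space, the CM line bundle and the form $\omega_{\WP}$ for cscK manifolds with discrete automorphism group. It is therefore natural to ask the following.

\begin{ques}\label{ques}
Does a moduli space of polarized cscK manifolds have a compactification on which a single cohomology class computes the minimal CM degree, or the Weil--Petersson area, of every curve?
\end{ques}

This asks for much less than a proper K-moduli space. The boundary need not parametrize anything, and the class need not be rational or positive. We show that the answer is negative nevertheless.

\begin{thm}\label{main}
For every $n\ge3$ there are a smooth quasi-projective variety $U$, a smooth projective family of polarized $n$-folds over $U$, and a number $0<\gamma_0<1$ with the following properties.
\begin{enumerate}
\item Every fiber has ample canonical bundle, and its polarization contains a cscK metric.
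\item For every rational $\gamma\in(\gamma_0,1)$ there are a dense open subset $C^\circ_\gamma\subset\P^1$ and a morphism $C_\gamma^\circ\to U$ such that the induced family $(X,L)$ satisfies
\[
\CM_{\min}(X,L)=\int_{C^\circ_\gamma}\omega_{\WP}\ \in\ \Q+\Q_{>0}\cdot\log\gamma .
\]
\end{enumerate}
These numbers are transcendental, and their $\Q$-linear span is infinite dimensional.
\end{thm}

For $n=3$ one can take the double covers of $\P^2\times\P^1$ branched in bidegree $(10,68)$, polarized by the pull-back of $\O(1,9)$. With larger branch divisors, the polarization can be taken arbitrarily close to the canonical ray.

\begin{cor}\label{cor}
Let $\iota\colon U\to\overline M$ be any morphism to a proper algebraic space.
\begin{enumerate}
\item No class in $H^2(\overline M,\R)$ has degree $\int_{C_\gamma^\circ}\omega_{\WP}$ on the completion of $C_\gamma^\circ$ for every $\gamma$.
\item The form $\omega_{\WP}$ is not the pull-back of a closed positive $(1,1)$-current on $\overline M$ with bounded local potentials.
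\end{enumerate}
Moreover, no filling of the family over $C^\circ_\gamma$ attains the minimal CM degree, even if real polarizations are allowed.
\end{cor}

We do not decide Odaka's conjecture here. If it holds for arbitrary polarizations, as stated in \cite{Hat}, then these families have no K-semistable filling. Corollary \ref{cor} is unconditional, and it involves no choice of a stability condition for the boundary. We do not know whether Theorem \ref{main} holds for surfaces.

Several ingredients come from earlier work. Bounding the K-energy by the J-functional is due to Chen \cite{Ch00}, and toric models given by convex functions are used as in Donaldson \cite{Don}. The toric J-equation is a constant divergence equation for a map between polytopes; see \cite{Yao,CS}. We use such maps as calibrations, as is done for crystalline curvature in \cite{BNP}. The curved part of our minimizer resembles the degenerate limits of the J-flow in \cite{FL,DMS}. Analogous phenomena elsewhere are the transcendental volumes of \cite{KLM} and the Jacobi line bundle of \cite{BKK}, whose canonical extension descends to no compactification.

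\medskip
\noindent{\bf Sketch of the proof of the main theorem.}
We degenerate the branch divisor by attaching powers of $t$ to its monomials. A piecewise linear convex function $u$ on the moment polytope then gives a filling. When the slopes of $u$ lie in a certain quadrilateral, its CM degree is an affine function of $u$. This bounds $\CM_{\min}$ from above.

The Weil--Petersson area is at most $\CM_{\min}$. We bound the area from below by estimating the K-energy of the fibers. Each vector field of constant divergence on the polytope, with suitable range and boundary values, gives one such bound.

Finally we write down a convex function and a vector field for which the two bounds agree. The function is not piecewise linear, since part of its graph is a cylinder over a hyperbola. Integration over this part produces the logarithm. Varying the degeneration moves an endpoint of the hyperbola, while $U$ stays fixed.

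\section{Preliminaries}

This section fixes normalizations and recalls the analytic results that we use.

\subsection{The CM degree}

Let $(\X,\L)\to C$ be a polarized family of relative dimension $n$ over a projective curve. Write
\begin{align*}
\chi(\X_t,k\L_t)&=a_0k^n+a_1k^{n-1}+\cdots,\\
\chi(\X,k\L)&=b_0k^{n+1}+b_1k^n+\cdots
\end{align*}
for divisible $k$. We multiply the CM degree of \cite{Oh} by a positive rational constant and put
\[
\CM(\X,\L)=\frac{2\,n!}{a_0}\bigl(a_1b_0-a_0b_1+(1-g(C))a_0^2\bigr).
\]
If $\X$ is normal, asymptotic Riemann--Roch gives
\begin{equation}\label{CM}
\CM(\X,\L)=K_{\X/C}\cdot\L^n-\frac{\mu}{n+1}\L^{n+1},
\qquad \mu=\frac{nK_{\X_t}\cdot\L_t^{n-1}}{\L_t^n}.
\end{equation}
Normalizing a filling preserves $a_0,a_1,b_0$ and does not decrease $b_1$. Hence it does not increase the CM degree.

A \emph{real polarization} of a normal filling is a relatively ample class $\L+\sum x_jD_j$, where $x_j\in\R$ and the $D_j$ are Cartier divisors supported over $C\setminus C^\circ$. Its CM degree is defined by \eqref{CM}.

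\subsection{The K-energy}

We write Hermitian metrics additively. The curvature of $\phi$ is $\omega_\phi=dd^c\phi$, with $dd^c=\frac{i}{2\pi}\partial\bar\partial$. We call $\phi$ \emph{positive} if $\omega_\phi$ is K\"ahler.

Let $L$ and $H$ be $\Q$-line bundles on a projective manifold $V$ of dimension $n$, with $L$ ample, and put $\mu=nH\cdot L^{n-1}/L^n$. On pairs of smooth metrics $\phi$ on $L$ and $\tau$ on $H$ there is a functional $F$, unique up to a constant, with differential
\begin{equation}\label{dF}
dF=\int_V\dot\tau\,\omega_\phi^n+\int_V\dot\phi\,\bigl(n\,\omega_\tau\wedge\omega_\phi^{n-1}-\mu\,\omega_\phi^n\bigr).
\end{equation}
Indeed, this one-form is closed by integration by parts.

When $H=K_V$, a metric $\tau$ is the same as a volume form $e^\tau$. By the Chen--Tian formula \cite{Ch00}, the K-energy of a positive $\phi$ is
\begin{equation}\label{mab}
M(\phi)=F(\phi,\log\omega_\phi^n)=F(\phi,\tau)+\int_V\log\frac{\omega_\phi^n}{e^\tau}\;\omega_\phi^n .
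\end{equation}
Jensen's inequality then gives, for every $\tau$,
\begin{equation}\label{jensen}
M(\phi)\ge F(\phi,\tau)-L^n\log\Bigl(\frac1{L^n}\int_Ve^\tau\Bigr).
\end{equation}

\begin{thm}\label{known}
With this notation, the following hold.
\begin{enumerate}
\item \textup{(\cite{Ch00,Ch04})} If $\tau$ is positive, then $F(\cdot,\tau)$ is convex along the weak geodesic joining two smooth positive metrics.
\item \textup{(\cite{We})} If $\tau$ is positive and $\mu L-(n-1)H$ is ample, there is a unique K\"ahler form $\omega\in c_1(L)$ with $n\,\omega_\tau\wedge\omega^{n-1}=\mu\,\omega^n$.
\item \textup{(\cite{SW,CC})} If $H=K_V$ and $\mu L-(n-1)H$ are ample, the K-energy is proper and $c_1(L)$ contains a cscK metric.
\item \textup{(\cite{BB})} A cscK metric minimizes the K-energy. It is unique in its class if $V$ has no nonzero holomorphic vector field.
\end{enumerate}
\end{thm}

The initial velocity of the geodesic from $\phi'$ to $\phi$ is bounded by $\sup|\phi-\phi'|$. So (1) and \eqref{dF} imply, for positive $\phi,\phi',\tau$,
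\begin{equation}\label{convex}
F(\phi,\tau)-F(\phi',\tau)\ge-\sup|\phi-\phi'|\int_V\bigl|n\,\omega_\tau\wedge\omega_{\phi'}^{n-1}-\mu\,\omega_{\phi'}^n\bigr| .
\end{equation}

\subsection{The Weil--Petersson area}

Let $f\colon(X,L)\to C^\circ$ be a smooth family of cscK manifolds with finite automorphism groups. For smooth metrics $\phi$ on $L$ and $\tau$ on $K_{X/C^\circ}$, consider the fiber integral
\[
\Theta(\phi,\tau)=f_*\Bigl(\omega_\tau\wedge\omega_\phi^n-\frac{\mu}{n+1}\omega_\phi^{n+1}\Bigr).
\]
The cscK metrics of the fibers are induced by a smooth metric $\phi_*$ on $L$, and the \emph{Weil--Petersson form} is
\[
\omega_{\WP}=\Theta(\phi_*,\log\omega_{\phi_*}^n).
\]
By \cite[Theorem 7.8]{FS}, this is a positive constant multiple of the $L^2$ metric on Kodaira--Spencer classes. In particular $\omega_{\WP}\ge0$. We put $\Area(X,L)=\int_{C^\circ}\omega_{\WP}$. With this normalization, the area of a complete smooth family is its CM degree.

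Fix any $\phi$ and $\tau$, and define
\[
g(t)=\min M-F(\phi,\tau),
\]
where both terms are computed on $X_t$. Integrating \eqref{dF} along a segment gives $\omega_{\WP}=\Theta(\phi,\tau)+dd^cg$. At a puncture $o\in C\setminus C^\circ$ with local coordinate $t$, let $g_o(\ell)$ be the mean of $g$ on the circle $|t|^2=e^{-\ell}$.

\begin{lem}\label{stokes}
If $\Theta(\phi,\tau)$ is integrable, then
\[
\Area(X,L)=\int_{C^\circ}\Theta(\phi,\tau)+\sum_{o}\lim_{\ell\to\infty}\frac{g_o(\ell)}{\ell},
\]
and the limits exist in $(-\infty,+\infty]$.
\end{lem}

\begin{proof}
By Stokes' theorem, the integral of $dd^cg$ outside the circles is $\sum_og_o'(\ell)$. As $dd^cg$ is the sum of a nonnegative form and an integrable one, each $g_o'(\ell)$ has a limit in $(-\infty,+\infty]$. The quotient $g_o(\ell)/\ell$ has the same limit.
\end{proof}

\begin{prop}\label{easy}
Every filling $(\X,\L)$ of degree $d$ satisfies
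\[
d\cdot\Area(X,L)\le\CM(\X,\L).
\]
The same holds for real polarizations.
\end{prop}

\begin{proof}
The area is multiplicative under base change, so we may assume $d=1$. We may also assume that $\X$ is normal. Let $\mathcal Z\to\X$ be a resolution which is an isomorphism over $C^\circ$. Choose a smooth metric $\phi$ on the pull-back of $\L$ which is positive on the fibers over $C^\circ$, and a smooth metric $\tau$ on $K_{\mathcal Z/C}$. Then $\Theta(\phi,\tau)$ is integrable with integral $\CM(\X,\L)$.

Restriction of $n$-forms to fibers extends to a homomorphism $\Omega^n_{\mathcal Z}\to K_{\mathcal Z/C}$. Hence the fiberwise ratio $\omega_\phi^n/e^\tau$ is bounded above. By \eqref{mab}, $g\le M(\phi)-F(\phi,\tau)$ is bounded above, and Lemma \ref{stokes} applies.
\end{proof}

\section{Degeneration of double covers}

We now construct the families, and reduce the computation of their minimal CM degree to a problem on a polytope.

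\subsection{Construction}\label{construct}

Fix an integer $\kappa\ge2$ and a rational number $\lambda>0$ with $1+3/\kappa<\lambda^2<4$. Put
\[
\alpha=1/\kappa,\qquad c=2+\lambda\in(3,4),\qquad r=16/\lambda>8.
\]
On $Y=\P^2\times\P^1$ consider
\[
L_Y=\O(1,r),\qquad H=\O(\kappa,16\kappa),\qquad B=H-K_Y .
\]
Let $U\subset H^0(Y,2B)$ be the open set of sections with smooth zero divisor. Over $U$ we have the family of double covers $\pi\colon X_s\to Y$ branched along $\{s=0\}$, polarized by $\pi^*L_Y$. We have $K_{X_s}=\pi^*H$ and $\mu=\kappa c$. The class
\[
\mu L_Y-2H=\O\bigl(\kappa\lambda,\ \kappa r(2-\lambda)\bigr)
\]
is ample. Hence every $X_s$ has a cscK metric by Theorem \ref{known}(3). The example in the introduction is $\kappa=2$, $\lambda=16/9$.

Let $z=(z_1,z_2,z_3)$ be torus coordinates on $Y$. The polytopes of $L_Y$, $H$ and $B$ are
\begin{align*}
P&=\{p_1,p_2\ge0,\ p_1+p_2\le1,\ 0\le p_3\le r\},\\
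Q&=\{q_1,q_2\ge0,\ q_1+q_2\le\kappa,\ 0\le q_3\le16\kappa\},\\
Q^+&=\{q_1,q_2\ge-1,\ q_1+q_2\le\kappa+1,\ -1\le q_3\le16\kappa+1\}.
\end{align*}
The degeneration depends on a rational number $\theta\in(0,1)$. Let $N$ be its denominator, let $q^0=(\kappa,0,1)$, and let $T\subset\R^3$ be the convex hull of
\[
(0,0,0),\quad(-\theta,-\theta,0),\quad(-\theta,-\theta,1-\theta),\quad(0,0,1).
\]
Define
\[
e(q)=\max_{w\in T}\langle w,q-q^0\rangle\ \ge0 .
\]
For $q\in Q$, write $q'=\kappa-q_1-q_2\ge0$ and $q''=q_3-1$. Then
\begin{equation}\label{cells}
e(q)=\begin{cases}
\theta q'&\text{if }q''\le0,\\
\theta q'+(1-\theta)q''&\text{if }0\le q''\le q',\\
q''&\text{if }q'\le q''.
\end{cases}
\end{equation}
These three pieces of $Q$ are lattice polytopes.

Fix an integer $A\ge N\max_{Q^+}e$ and put
\[
s_t=\sum_{m\in2Q^+\cap\Z^3}c_m(t)\,t^{2Ne(m/2)}z^m ,
\]
where the $c_m$ are general polynomials of degree $2A-2Ne(m/2)$. All exponents of $t$ are integers, and $s$ is a section of $2B\boxtimes\O(2A)$ on $Y\times\P^1$.

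For each $t\in\P^1\setminus\{0\}$, the evaluation $(c_m)\mapsto s_t$ is onto $H^0(Y,2B)$. Since $2B$ separates $2$-jets, the sections with a singularity worse than a node form a subset of codimension at least two. So for general $c_m$, the divisor of $s_t$ has at most nodes for all $t\ne0$, and it is smooth on a dense open set $C^\circ\subset\C^*$. Let $(X,L)\to C^\circ$ be the resulting family.

\subsection{Comparison of the CM degree and the area}

For a facet $S$ of $P$, let $d\sigma$ be its lattice measure. Let $\nu_S$ be the maximum on $Q$ of the primitive outer normal of $S$. Thus $\nu_S=\kappa$ for $p_1+p_2=1$, $\nu_S=16\kappa$ for $p_3=r$, and $\nu_S=0$ otherwise. For a continuous function $u$ on $P$ with integrable gradient, put
\[
\Lambda(u)=\mu\int_Pu-\sum_S\nu_S\int_Su\,d\sigma,
\qquad
I(u)=\int_P\langle q^0,\nabla u\rangle+\Lambda(u).
\]
Both functionals vanish on constants. By the divergence theorem, $I$ is continuous for uniform convergence.

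\begin{prop}\label{upper}
Let $u$ be the maximum of finitely many rational affine functions with slopes in $T$. Then
\[
\CM_{\min}(X,L)\le12\bigl(A|P|+N\,I(u)\bigr).
\]
\end{prop}

\begin{proof}
Let $P_i$ be the domains of linearity of $u$ and $w_i$ its slopes. Choose $d$ with all $dw_i$ integral and make the base change $t=t'^d$. For a large integer $R$, the polytope
\[
\{(p,k)\in P\times\R: dNu(p)\le k\le R\}
\]
defines a polarized toric variety $(\Y,\mathcal A)\to\P^1$, which is trivial with fiber $(Y,L_Y)$ away from $0$. Its toric divisors are the horizontal divisors $G_S$, the fiber $Y_\infty$, and the components $E_i$ of the central fiber. The central fiber is reduced, so $K_{\Y/\P^1}=-\sum G_S$.

The order of $z^mt'^k$ along $E_i$ is $k-dN\langle w_i,m\rangle$. Since $w_i\in T$, we have $e(q)\ge\langle w_i,q-q^0\rangle$, with equality at $q^0$. Thus $s$ has order $-2dN\langle w_i,q^0\rangle$ along $E_i$. It follows that
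\[
\operatorname{div}(s)=\mathcal D-2\Bigl(\sum_S(\nu_S+1)G_S+dN\sum_i\langle w_i,q^0\rangle E_i+dA\,Y_\infty\Bigr),
\]
where $\mathcal D$ is reduced and horizontal.

Let $\pi\colon\X\to\Y$ be the normalization in the field generated by $\sqrt s$. Then $(\X,\pi^*\mathcal A)$ is a filling of degree $d$. In codimension one $\pi$ is branched exactly along $\mathcal D$. So, as Weil divisors,
\[
K_{\X/\P^1}\sim\pi^*\Bigl(\sum_S\nu_SG_S+dN\sum_i\langle w_i,q^0\rangle E_i+dA\,Y_\infty\Bigr).
\]
The intersection numbers are
\begin{gather*}
\mathcal A^3\cdot G_S=6\int_S(R-dNu)\,d\sigma,\qquad \mathcal A^3\cdot E_i=6|P_i|,\\
\mathcal A^3\cdot Y_\infty=6|P|,\qquad \mathcal A^4=24\int_P(R-dNu).
\end{gather*}
Hence \eqref{CM} gives $\CM(\X,\pi^*\mathcal A)=12d\,(A|P|+N I(u))$.
\end{proof}

The lower bound needs two lemmas. The canonical system of $X_t$ contains the forms
\[
\Omega_q=\frac{z^q}{\sqrt{s_t}}\,\frac{dz_1\wedge dz_2\wedge dz_3}{z_1z_2z_3},\qquad q\in Q\cap\Z^3 .
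\]
Put $\ell=-\log|t|^2$. The volume form $\sum_q|t|^{2Ne(q)}|\Omega_q|^2$ is the pull-back of a positive metric $\tau_t$ on $H$, invariant under the compact torus. In the coordinates $w_j=\log|z_j|^2$,
\[
\tau_t(w)=\log\sum_{q\in Q\cap\Z^3}\exp\bigl(\langle q,w\rangle-N\ell\,e(q)\bigr).
\]
Since the pieces in \eqref{cells} are lattice polytopes,
\begin{equation}\label{fenchel}
\tau_t(w)\ge\langle q,w\rangle-N\ell\,e(q)\qquad\text{for every real point }q\in Q .
\end{equation}

\begin{lem}\label{volume}
As $t\to0$, we have $\int_{X_t}e^{\pi^*\tau_t}=O(\ell^3)$.
\end{lem}

\begin{proof}
Choose a smooth toric modification $W\to Y\times\A^1$ on which the monomials $t^{2Ne(m/2)}z^m$ generate an invertible fractional ideal. Locally write $s=\chi\tilde s$, where the monomial $\chi$ is a generator. By Bertini's theorem, $\{\tilde s=0\}$ is transversal to every torus orbit of $W$.

For $q\in Q\cap\Z^3$, the function $t^{2Ne(q)}z^{2q}/\chi$ is regular. It vanishes on each horizontal toric divisor, because $2q$ is an interior point of $2Q^+$.

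Near a point over $t=0$, choose coordinates $\zeta_0,\dots,\zeta_3$ with $|\zeta_j|\le1$, so that the toric divisors and $\{\tilde s=0\}$ are coordinate hyperplanes and $t$ is a constant multiple of $\zeta_0^{n_0}\cdots\zeta_k^{n_k}$, with all $n_j>0$. On the fiber over $t$ we obtain
\[
|t|^{2Ne(q)}|\Omega_q|^2\le\mathrm{const}\cdot\prod_{1\le j\le k}\frac{|d\zeta_j|^2}{|\zeta_j|^2}\prod_{j>k}\frac{|d\zeta_j|^2}{|\zeta_j|}.
\]
There $|\zeta_j|\ge\mathrm{const}\cdot|t|$ for $j\le k$, so the integral is $O(\ell^k)$. Finitely many such charts cover the central fiber.
\end{proof}

\begin{lem}\label{toric}
Let $\tau$ be a positive torus-invariant metric on $H$. There is a positive torus-invariant metric $\psi$ on $L_Y$ such that, on every $X_t$ with $t\in C^\circ$,
\[
F(\phi,\pi^*\tau)\ge F(\pi^*\psi,\pi^*\tau)\qquad\text{for all positive }\phi .
\]
\end{lem}

\begin{proof}
Theorem \ref{known}(2) on $Y$ gives $\psi$ with $3\omega_\tau\wedge\omega_\psi^2=\mu\omega_\psi^3$. It is invariant by uniqueness. The same equation holds after pull-back to $X_t$. Approximate the semipositive metrics $\pi^*\psi$ and $\pi^*\tau$ smoothly by positive ones, and use these as $\phi'$ and $\tau$ in \eqref{convex}. The right hand side tends to zero, which proves the claim.
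\end{proof}

\begin{defn}
A measurable map $\xi\colon P\to Q$ is \emph{admissible} if
\[
\int_P\langle\xi,\nabla u\rangle+\Lambda(u)=0
\]
for every continuous convex function $u$ on $P$ with integrable gradient.
\end{defn}

This holds if $\xi$ has distributional divergence $\mu$ and outward flux $\nu_S\,d\sigma$ on each facet $S$.

\begin{prop}\label{lower}
If $\xi$ is admissible, then
\[
\Area(X,L)\ge12\Bigl(A|P|-N\int_Pe(\xi)\Bigr).
\]
\end{prop}

\begin{proof}
The double cover of $Y\times\P^1$ defined by $s$ has relative canonical bundle $\pi^*(H\boxtimes\O(A))$. As reference metrics $\phi_0,\tau_0$, take the pull-backs of product Fubini--Study metrics on $L_Y$ and $H\boxtimes\O(A)$. Then
\[
\int_{C^\circ}\Theta(\phi_0,\tau_0)=2A\,L_Y^3=12A|P| .
\]
By Lemma \ref{stokes}, it remains to bound $g=\min M-F(\phi_0,\tau_0)$ from below at the punctures.

Near a puncture other than $0$, the branch divisors have at most nodes. The integrals $\int_{X_t}e^{\tau_0}$ are therefore bounded: in Morse coordinates they are controlled by the integrals of $|\zeta_1^2+\zeta_2^2+\zeta_3^2-\varepsilon|^{-1}$ over a ball, which are bounded in $\varepsilon$. So $g$ is bounded below by \eqref{jensen} and Lemma \ref{toric}.

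Now let $t\to0$. Let $\psi,\tau$ be positive invariant metrics on $L_Y,H$, viewed as convex functions of $w$, and let $u$ be the Legendre transform of $\psi$. It is continuous on $P$, and $\nabla u$ has logarithmic growth at $\partial P$. We claim that on $Y$
\begin{equation}\label{legendre}
F(\psi,\tau)=6\Bigl(\int_P\tau(\nabla u)+\Lambda(u)\Bigr)+\mathrm{const}.
\end{equation}
Indeed, the moment map pushes $\omega_\psi^3$ to six times Lebesgue measure, and $\dot u=-\dot\psi$. Moreover
\[
3\,\omega_\tau\wedge\omega_\psi^2=\operatorname{div}(\nabla\tau\circ\nabla u)\;\omega_\psi^3 .
\]
The map $\nabla\tau\circ\nabla u$ is smooth on $P$ and sends each facet to the corresponding facet of $Q$. After integration by parts, the differential of the right hand side of \eqref{legendre} is thus \eqref{dF}.

Take $\tau=\tau_t$ and the metric $\psi$ of Lemma \ref{toric}. By \eqref{fenchel} with $q=\xi(p)$, and by admissibility,
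\[
\int_P\tau_t(\nabla u)+\Lambda(u)\ge-N\ell\int_Pe(\xi).
\]
Pull-back by $\pi$ doubles differences of values of $F$. Together with \eqref{jensen} and Lemmas \ref{volume} and \ref{toric}, this gives
\[
g(t)\ge-12N\ell\int_Pe(\xi)-O(\log\ell).\qedhere
\]
\end{proof}

\section{Proof of the main theorem}

It remains to make the two bounds meet. Choose a rational number $\beta$ with $2+\sqrt{1+3\alpha}<\beta<c$, and take
\[
\theta=\frac{3\alpha}{(\beta-1)(\beta-3)}\in(0,1)
\]
in Subsection \ref{construct}. On $P$ write $x=p_1+p_2$ and $y=p_3$. For functions of $x$ and $y$, Lebesgue measure becomes $x\,dx\,dy$. Put $x_0=3/c$ and $b=\beta/c$, so that $x_0<b<1$, and define
\[
a(x)=\begin{cases}
\theta\Bigl(\dfrac{\beta^2}{3c}-x\Bigr)&\text{for }0\le x\le b,\\[2ex]
\dfrac{\alpha x}{cx-1}&\text{for }b\le x\le1 .
\end{cases}
\]
The two formulas agree at $b$, where the right derivative is $-\alpha/(\beta-1)^2>-\theta$. So $a$ is positive and convex, with slopes in $[-\theta,0]$. The numbers
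\[
y_0=a(b)=\frac{\alpha\beta}{c(\beta-1)},\qquad y_1=a(x_0)=\frac{\alpha(\beta+3)}{c(\beta-1)}
\]
satisfy $y_0<y_1<\min\{2y_0,1\}$. Finally, put
\[
u_*=\max\bigl\{a(x),\ y+\theta(x_0+y_1-x-y),\ y\bigr\}.
\]
This is a convex function on $P$ with slopes in $T$.

\begin{lem}\label{key}
There is an admissible $\xi$ such that $e(\xi)=\langle\nabla u_*,\xi-q^0\rangle$ almost everywhere.
\end{lem}

\begin{proof}
We look for
\[
\xi=\kappa\cdot(\rho p_1/x,\ \rho p_2/x,\ \eta),
\]
where $\rho(x,y)$ is Lipschitz in $x$ and $\eta(x,y)$ is Lipschitz in $y$. Such a field is admissible if
\begin{equation}\label{div}
\frac1x\,\partial_x(x\rho)+\partial_y\eta=c,\qquad 0\le\rho\le1,\qquad0\le\eta\le16,
\end{equation}
and $\rho(1,y)=1$, $\eta(x,0)=0$, $\eta(x,r)=16$.

Let $h=\min\{a,y_1\}$. The first term of $u_*$ is the maximum for $y<h(x)$. The second is the maximum on the triangle $y_1<y<x_0+y_1-x$, and the third is the maximum elsewhere. By \eqref{cells}, the required identity follows from these conditions:
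\begin{enumerate}
\item[(a)] $\eta\le\alpha$ where $y<h(x)$, and there also $\rho=1$ if $x>b$;
\item[(b)] $0\le\eta-\alpha\le1-\rho$ on the triangle;
\item[(c)] $\eta-\alpha\ge1-\rho$ elsewhere.
\end{enumerate}
We define the field on three horizontal strips. Put
\[
\rho_0(x)=\min\{cx/3,1\},\qquad
j(x)=c-\frac{(x\rho_0)'}{x}=\begin{cases}c/3&\text{for }x<x_0,\\ c-1/x&\text{for }x>x_0.\end{cases}
\]
Then $1<j<3$, and $jh=\alpha$ for $x\ge b$.

\smallskip
\emph{The middle strip $y_0\le y\le2$.} Set
\[
\rho=\rho_0(x),\qquad \eta=\alpha+j(x)\bigl(y-h(x)\bigr).
\]
The equation in \eqref{div} holds, and $\eta-\alpha$ has the sign of $y-h$. For $x>x_0$ we have $\rho=1$. For $x<x_0$ we have
\[
(\eta-\alpha)-(1-\rho)=\tfrac c3\,(x+y-x_0-y_1).
\]
This proves (a)--(c) on the strip.

Let $\eta_-(x)$ and $\eta_+(x)$ be the values of $\eta$ at $y=y_0$ and $y=2$. Since $0<h<1$, we have $1+\alpha\le\eta_+\le7$. For $x\le b$ we have $j\le c-1/b=\alpha/y_0$ and $0\le h-y_0\le y_0$, so $0\le\eta_-\le\alpha$. For $x\ge b$ we have $\eta_-=jy_0$. In both cases
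\begin{equation}\label{etaminus}
0\le\eta_-\le cy_0 .
\end{equation}
In particular $0\le\eta\le7$ on this strip.

\smallskip
\emph{The bottom strip $0\le y\le y_0$.} Define
\[
D(x)=\begin{cases}
\dfrac{\alpha(\beta-3)}{3(\beta-1)}\,x^2&\text{for }0\le x\le x_0,\\[2ex]
\dfrac{c\theta}{3}\,x(b-x)^2&\text{for }x_0\le x\le b,\\[1ex]
0&\text{for }b\le x\le1 .
\end{cases}
\]
Substitution of $\theta$ shows that $D$ is continuous and that $D'=x(\alpha-jh)$ on each of the three intervals. Set
\[
\rho=\rho_-(x)=\rho_0(x)-\frac{D(x)}{y_0x},\qquad \eta=\frac{y}{y_0}\,\eta_-(x).
\]
Then $(x\rho_-)'=x(c-\eta_-/y_0)$, which is the equation in \eqref{div}. By \eqref{etaminus}, this derivative lies between $0$ and $c$. Together with $D\ge0$ and $\rho_-(1)=1$, this yields
\begin{equation}\label{rhominus}
0\le\rho_-\le\rho_0,\qquad 1-\rho_-\le1-x\rho_-\le4(1-x).
\end{equation}
For $x<b$ the strip lies below the graph of $h$, and $\eta\le\alpha$, so (a) holds. For $x\ge b$ we have $\rho=1$ and $\eta=jy=\alpha+j(y-h)$, so (a) and (c) hold.

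\smallskip
\emph{The top strip $2\le y\le r$.} Let $\eta$ be affine in $y$, with value $\eta_+(x)$ at $y=2$ and value $16$ at $y=r$. Set
\[
\rho=\rho_+(x)=\frac{rx-y_0\rho_--(2-y_0)\rho_0}{r-2}.
\]
Using $cr=2r+16$, we find
\[
(r-2)(x\rho_+)'=x(2r-2c+\eta_+)=x\bigl(c(r-2)-(16-\eta_+)\bigr),
\]
which is again the equation in \eqref{div}. We have $\rho_+(1)=1$. Also $\rho_+\ge0$, because $\rho_-\le\rho_0\le4x/3$. By \eqref{rhominus},
\begin{align*}
(r-2)(1-\rho_+)&=r(1-x)-y_0(1-\rho_-)-(2-y_0)(1-\rho_0)\\
&\ge(r-8)(1-x)\ge0 .
\end{align*}
Since $x_0+y_1<2$, only (c) concerns this strip. It holds because $\eta\ge1+\alpha$.

By construction $\eta$ is continuous across $y=y_0$ and $y=2$, and the boundary values are as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
First let $n=3$, and take the family over $U$ from Subsection \ref{construct}. Statement (1) was checked there. Note that $U$ does not depend on $\beta$.

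Approximating $a$ by the maximum of finitely many rational tangent lines, we see that $u_*$ is a uniform limit of functions allowed in Proposition \ref{upper}. For the field $\xi$ of Lemma \ref{key}, admissibility gives
\[
I(u_*)=\int_P\langle q^0-\xi,\nabla u_*\rangle=-\int_Pe(\xi).
\]
Hence Propositions \ref{lower}, \ref{easy} and \ref{upper} give
\[
\Area(X,L)=\CM_{\min}(X,L)=12\bigl(A|P|+N\,I(u_*)\bigr).
\]

We compute $I(u_*)$ modulo $\Q$. Let $v=\max\{a(x)-y,0\}$. The difference $u_*-v$ equals $y$ for $x\ge x_0$, so it is a rational piecewise linear function. Therefore $I(u_*)\equiv I(v)$. We have
\begin{align*}
\frac{I(v)}{\kappa}&=\int_0^1\Bigl((a'-\alpha)a+\frac c2a^2\Bigr)x\,dx-\frac{a(1)^2}{2}\\
&=\int_0^1\Bigl(\frac{cx-1}{2}\,a^2-\alpha xa\Bigr)dx .
\end{align*}
The integral over $[0,b]$ is rational. The integral over $[b,1]$ is
\[
-\frac{\alpha^2}{2}\int_b^1\frac{x^2}{cx-1}\,dx\equiv\frac{\alpha^2}{2c^3}\log\frac{\beta-1}{c-1}\pmod\Q .
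\]
Thus, with $\gamma=(\beta-1)/(c-1)$,
\[
\Area(X,L)=\CM_{\min}(X,L)\ \in\ \Q+\frac{6N}{\kappa c^3}\log\gamma .
\]
As $\beta$ varies, $\gamma$ takes every rational value in $(\gamma_0,1)$, where
\[
\gamma_0=\frac{1+\sqrt{1+3\alpha}}{1+\lambda}.
\]
This proves (2) for $n=3$.

For $n>3$, take the product with $(Z,K_Z)$, where $Z$ is a fixed product of $n-3$ curves of genus two. The product metrics are cscK, and $\mu$ increases by $n-3$. The binomial expansion shows that $\omega_{\WP}$, and the CM degree of each normal filling, are multiplied by $\binom n3K_Z^{n-3}$. So the CM degrees of product fillings, divided by their degrees, approach the area. Proposition \ref{easy} then gives (2).

By the Hermite--Lindemann theorem, $\log\gamma$ is transcendental. The rational numbers in $(\gamma_0,1)$ generate the multiplicative group $\Q_{>0}$. So the $\Q$-span of $1$ and the areas contains the logarithm of every prime. These logarithms are linearly independent over $\Q$.
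\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Each map $C^\circ_\gamma\to\overline M$ extends to $\P^1$. The group $H_2(\overline M,\Z)$ is finitely generated, so the values of a real cohomology class on it span a finite dimensional $\Q$-vector space. This proves (1).

A closed positive $(1,1)$-current with bounded local potentials defines a class in $H^2(\overline M,\R)$. Its pull-back to $\P^1$ represents the pulled back class and has no mass at points. Hence (2) follows from (1).

Finally, suppose that a normal filling of degree $d$, with a real polarization $\L+\sum x_jD_j$, has CM degree $d\cdot\CM_{\min}(X,L)$. The expression \eqref{CM} is a polynomial in the $x_j$ with rational coefficients. Relative ampleness is an open condition, so by Proposition \ref{easy} the given point is a local minimum of this polynomial. Its complex critical values form a finite set which is stable under all automorphisms of $\C$, and so they are algebraic. This contradicts the transcendence of $\CM_{\min}(X,L)$.
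\end{proof}

\end{document}
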